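\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title{Regular positive cones and Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A left order is of circle type if it is read off an action on the line which commutes with a translation. We show that the fundamental group of a closed orientable hyperbolic $3$-manifold has a regular positive cone of circle type if and only if the manifold carries an $\R$-covered Anosov flow with co-orientable weak stable foliation. We list all such cones, and show that none is finitely generated. On the way, we extend Stallings' fibration theorem to left orders of circle type: such an order comes from a slithering exactly when its positive and negative cones are coarsely connected. In particular, the manifold then has a taut foliation, as the $L$-space conjecture predicts.
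\end{abstract}

\maketitle

\section{Introduction}

The positive cone of a left order is the set of elements greater than the identity. It is \emph{regular} if it is represented by a language which a finite state automaton accepts. Negative curvature is known to work against regularity. Calegari \cite{CalProblems} showed that no regular language of geodesics represents a positive cone of a hyperbolic $3$-manifold group, and Su \cite{Su} extended this to quasi-geodesic languages in all acylindrically hyperbolic groups. Free products \cite{HS} and non-abelian limit groups \cite{AABR} have no regular positive cone at all. Antol\'in, Rivas and Su \cite{ARS} asked what happens in hyperbolic groups when the language is arbitrary.

In this paper, we show that on a closed hyperbolic $3$-manifold an automaton for a positive cone can force the existence of an Anosov flow. We say that a positive cone $P$ is \emph{of circle type} if the group acts on $\R$ by increasing homeomorphisms commuting with $x\mapsto x+1$, without a global fixed point, and $g(0)\geq 0$ for all $g\in P$. Examples come from homomorphisms to $\R$, from representations in $\widetilde{\mathrm{PSL}}_2(\R)$, and from actions on the circle with vanishing Euler class. The finitely generated cones of \cite{Su} are also of circle type, since they have a cofinal central element.

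Throughout, $M$ is a closed connected orientable hyperbolic $3$-manifold and $G=\pi_1(M)$. An Anosov flow on $M$ is \emph{$\R$-covered} if the weak stable leaves in the universal cover $\tM$ form a line. A co-orientation of the weak stable foliation orders this line. If $L$ is a leaf with non-trivial stabilizer $\langle c\rangle$, then
$$P(L,c)=\{g\in G : gL>L\}\cup\{c^n : n\geq 1\}$$
is a positive cone.

\begin{theorem}\label{thm-main}
The group $G$ has a regular positive cone of circle type if and only if $M$ carries an $\R$-covered Anosov flow with co-orientable weak stable foliation. More precisely, the regular positive cones of circle type are exactly the cones $P(L,c)$ of such flows.
\end{theorem}

The substance of the theorem is the passage from the automaton to the flow. The other direction is short. It shows that the quasi-geodesic hypothesis in \cite[Theorem 1.4]{Su} is needed.

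The first step uses only the geometry of the cone. By Stallings \cite{Stallings} and Bieri, Neumann and Strebel \cite{BNS}, an epimorphism $G\to\Z$ comes from a fibration over the circle exactly when the preimages of both half-lines are coarsely connected. We prove the analogous statement for left orders, with Thurston's slitherings (Definition \ref{def-slither}) in place of fibrations.

\begin{theorem}\label{thm-stallings}
For a positive cone $P$ of $G$, the following are equivalent.
\begin{enumerate}
\item $P$ is of circle type, and both $P$ and $P\inv$ are coarsely connected.
\item There is a slithering of $M$, with a leaf $L\subset\tM$, such that $gL\geq L$ for all $g\in P$.
\end{enumerate}
\end{theorem}

The $L$-space conjecture \cite{BGW,Juhasz} predicts that $M$ has a co-orientable taut foliation whenever $G$ is left-orderable. Slitherings are such foliations, so we obtain a case of this implication.

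\begin{corollary}\label{cor-Lspace}
If $G$ has a positive cone $P$ of circle type which is regular, or more generally has $P$ and $P\inv$ coarsely connected, then $M$ has a co-orientable taut foliation and is not an $L$-space.
\end{corollary}

Su \cite{Su} constructed finitely generated cones on $F_2\times\Z$ and on infinite families of other groups with centre. Nothing of this type exists on $G$.

\begin{corollary}\label{cor-fg}
No regular positive cone of circle type is isolated in the space of left orders of $G$. In particular, no positive cone of circle type is finitely generated as a semigroup.
\end{corollary}

Theorem \ref{thm-main} also turns results on flows into results on automata.

\begin{corollary}\label{cor-eight}
Suppose that $M$ is obtained by $r$-surgery on the figure-eight knot. Then $G$ has a regular positive cone of circle type if and only if $r$ is an integer.
\end{corollary}

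The closest earlier work is that of Calegari and Loukidou \cite{Zippers,Wheels}. They associate a pseudo-Anosov flow to every quasimorphism of $G$ with coarsely connected level sets, and they point out in \cite{Zippers} that a direct passage from left orders to foliations is missing. Their theorem is an essential input for Theorem \ref{thm-stallings}. We combine it with an averaging argument in the spirit of Schwartzman's construction of cross-sections \cite{Schwartzman}. Coarse connectivity of positive cones was introduced in \cite{AABR}, and the description of $\R$-covered Anosov flows by triples of points is due to Thurston \cite{Thurston}.

Our classification does not cover every left order. An action of a finitely generated group on the line without a global fixed point is of one of three types \cite[Section 3.5]{DNR}, and circle type accounts for two of them. We prove nothing about regular orders of the third type, whose dynamical realization is globally contracting.

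The paper is organized as follows. Section \ref{sec-bg} collects the definitions and the results which we quote. In Section \ref{sec-monotone}, we show that an automaton for a positive cone provides monotone paths in the Cayley graph. Section \ref{sec-slither} proves Theorem \ref{thm-stallings}, and does not use automata. In Section \ref{sec-anosov}, we use the monotone paths to identify the leaf space of the slithering with the universal cover of its circle at infinity, which produces the flow. Section \ref{sec-converse} proves the converse and the corollaries.

\section{Background}\label{sec-bg}

We fix a finite generating set $X=X\inv$ of $G$. A \emph{path} is an edge path in the Cayley graph, whose edges join $g$ to $gs$ for $s\in X$. A subset of $G$ is \emph{coarsely connected} if some bounded neighbourhood of it is connected.

\subsection{Positive cones and actions on the line}
A \emph{positive cone} is a subsemigroup $P$ with $G=P\sqcup P\inv\sqcup\{1\}$. It defines the left order $g\prec g'\iff g\inv g'\in P$.

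\begin{definition}
A \emph{lifted action} is an action of $G$ on $\R$ by increasing homeomorphisms which commute with $x\mapsto x+1$, without a global fixed point. A positive cone $P$ is \emph{compatible} with it if $g(0)\geq0$ for all $g\in P$.
\end{definition}

Thus $P$ is of circle type if it is compatible with some lifted action. In that case $g(0)>0$ implies $g\in P$. Every increasing homeomorphism $u$ commuting with $x\mapsto x+1$ satisfies
\begin{equation}\label{eq-defect}
|u(x)-u(y)-(x-y)|<1\qquad\text{for all }x,y\in\R .
\end{equation}
Hence $\varphi(g)=g(0)$ is an unbounded quasimorphism for any lifted action.

\begin{lemma}\label{lem-reduce}
A positive cone of circle type is compatible with a lifted action which is either minimal or by integer translations.
\end{lemma}

\begin{proof}
Start with any compatible lifted action. Since $G$ is finitely generated, there is a non-empty minimal closed invariant set $\Lambda$. It is either discrete, or perfect and the only such set \cite[Section 3.5]{DNR}.

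If $\Lambda$ is discrete, then $G$ acts on $\Lambda\cong\Z$ through a non-trivial homomorphism $\tau:G\to\Z$. An element with $\tau(g)<0$ moves every point of $\R$ to the left, so $\tau\geq0$ on $P$. We use the action by the translations $\tau(g)$.

Otherwise, $\Lambda$ is invariant under $x\mapsto x+1$. Collapse the closure of each complementary interval to a point. The action becomes minimal, and $x\mapsto x+1$ descends to a homeomorphism without fixed points. Choose a coordinate in which this homeomorphism is the unit translation and the image of $0$ is $0$.
\end{proof}

\subsection{Regular languages}
A \emph{finite state automaton} is a finite directed graph with edges labelled by $X$, an initial state and a set of accept states. It accepts the labels of the directed paths from the initial state to an accept state. We may assume that every state lies on such a path. We write $\bar w$ for the element of $G$ represented by a word $w$. A cone $P$ is \emph{regular} if $P=\{\bar w: w\text{ is accepted}\}$ for some automaton. This does not depend on $X$ \cite{ARS}.

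\subsection{Slitherings}

\begin{definition}[Slithering]\label{def-slither}
A \emph{slithering} of $M$ is a topological fibre bundle $F:\tM\to\R$ whose fibres are planes, and which is equivariant for a lifted action. The fibres $L_x=F\inv(x)$ are the \emph{leaves}, and we order them by $x$.
\end{definition}

The leaves descend to a co-oriented foliation of $M$. It is taut, because every leaf is joined to a higher translate of itself by a transversal. After an isotopy the leaves are smooth \cite{CalSmooth}. By Candel's theorem \cite{Candel}, they carry an invariant metric which makes each $L_x$ a hyperbolic plane.

\begin{theorem}[\cite{Thurston,FenleyR,FP}]\label{thm-circle}
Let $F$ be a slithering of $M$.
\begin{enumerate}
\item The distance between two points in a leaf is bounded in terms of their distance in $\tM$. For $|x|\leq K$, the Hausdorff distance from $L_x$ to $L_0$ is bounded in terms of $K$. Hence a nearest point map $L_x\to L_0$ is a quasi-isometry with constants depending only on $K$.
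\item These maps identify all the circles $\partial L_x$ with one circle $S$. The isometries $g:L_x\to L_{g(x)}$ induce an action of $G$ on $S$, which is independent of $x$.
\item The action of $G$ on $S$ is minimal.
\end{enumerate}
\end{theorem}

An unbounded quasimorphism $\varphi$ is \emph{uniform} if its coarse level sets $\varphi\inv[-a,a]$, for $a$ large, are coarsely connected. We regard $\varphi$ as a function on $\tM$, defined up to a bounded error by way of an orbit of $G$. The next result is part of the $G$-Equivalence Theorem of \cite{Wheels}, whose proof uses work of Kim and of Calegari and Zung.

\begin{theorem}[Calegari and Loukidou \cite{Wheels}]\label{thm-CL}
Every uniform quasimorphism $\varphi$ of $G$ is adapted to a pseudo-Anosov flow on $M$. That is, $\varphi$ restricts to a quasi-isometry onto $\R$ along every flow line in $\tM$, and it tends to $+\infty$ in forward time.
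\end{theorem}

The flow lines of a pseudo-Anosov flow in $\tM$ are the fibres of a projection $\tM\to\mathcal O$, where $\mathcal O$ is a plane \cite{FM}.

\subsection{$\R$-covered Anosov flows}
A lifted action induces an action on
$$\Theta=\{(x,y,z)\in\R^3 : x<y<z<x+1\}.$$

\begin{theorem}[Barbot \cite{Barbot}, Fenley \cite{FenleyA}, Thurston {\cite[Section 7]{Thurston}}]\label{thm-triples}\leavevmode
\begin{enumerate}
\item Consider an $\R$-covered Anosov flow on $M$ with co-oriented weak stable foliation. In a suitable coordinate, the action on the leaf space is a minimal lifted action, and it is properly discontinuous and cocompact on $\Theta$. Point stabilizers are trivial or infinite cyclic. A non-trivial element with a fixed point has exactly two fixed points in $[0,1)$, one attracting and one repelling.
\item Conversely, a lifted action which is properly discontinuous and cocompact on $\Theta$ is the action on the weak stable leaf space of an $\R$-covered Anosov flow on $M$.
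\end{enumerate}
\end{theorem}

We recall why (2) holds. The manifold $\Theta/G$ is homeomorphic to $M$, by geometrization and Mostow rigidity. The flow decreases $y$ and fixes $x$ and $z$. By cocompactness, if two triples are close for an invariant metric, then each coordinate of either is less than the next coordinate of the other. So orbits which stay close in the future share $x$, and orbits which stay close in the past share $z$. The flow is therefore expansive, and by \cite{IM} it is topologically Anosov, with weak stable leaves the planes on which $x$ is constant. It is transitive since $M$ is atoroidal, so it is orbit equivalent to a smooth Anosov flow \cite{Shannon}.

\section{Accepted Words Induce Monotone Paths}\label{sec-monotone}

In this section, $P$ is a regular positive cone compatible with a lifted action. We attach a point of the line to each state of an automaton for $P$, and record the consequences.

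\begin{proposition}\label{prop-monotone}
There is a finite set $Y\subset\R$ containing $0$ with the following property. Let $g\prec g'$, and let $g=g_0,\dots,g_n=g'$ be the path labelled by an accepted word representing $g\inv g'$. Then there are $y_0,\dots,y_n\in Y$ such that
\begin{equation}\label{eq-monotone}
g(0)\leq g_0(y_0)\leq g_1(y_1)\leq\dots\leq g_n(y_n)\leq g'(0).
\end{equation}
\end{proposition}

\begin{proof}
For a state $q$, let $t_q$ be the infimum of $\bar v(0)$ over the words $v$ which lead from $q$ to an accept state. If $u$ leads from the initial state to $q$, then $\bar u\bar v(0)\geq0$ for all such $v$. So $t_q\geq\bar u\inv(0)$ is finite.

We have $t_q\geq0$ for the initial state, and $t_q\leq0$ for an accept state. If an edge labelled $s$ goes from $q$ to $q'$, then $t_q\leq s(t_{q'})$. Let $Y$ consist of $0$ and the points $t_q$. If the word visits the states $q_0,\dots,q_n$, take $y_i=t_{q_i}$.
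\end{proof}

For $U\subseteq\R$, set
$$N(U)=\{g\in G : g(Y)\cap U\neq\emptyset\}.$$
If $U$ is an interval, then any two elements $g,g'$ with $g(0),g'(0)\in U$ are joined by a path in $N(U)$, by \eqref{eq-monotone}.

\begin{corollary}\label{cor-connected}
Both $P$ and $P\inv$ are coarsely connected.
\end{corollary}

\begin{proof}
Any two elements of $P$ are joined in $N([0,\infty))$. Choose $b$ with $b(0)>\max Y$. Then $N([0,\infty))\,b\subseteq P$, so these paths stay near $P$. The argument for $P\inv$ is symmetric.
\end{proof}

\begin{corollary}\label{cor-minimal}
The cone $P$ is compatible with a minimal lifted action.
\end{corollary}

\begin{proof}
Otherwise, by Lemma \ref{lem-reduce}, we may assume that $G$ acts by translations through a non-trivial homomorphism $\tau:G\to\Z$. Let $H=\ker\tau$. Along an accepted word representing an element of $H$, \eqref{eq-monotone} gives $\tau(g_i)=-y_i$. The path therefore stays in finitely many cosets of $H$, and $H$ is language-convex in the sense of Su.

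By her criterion \cite[Proposition 4.2]{Su} and its proof, $P\cap H$ is represented by a regular language over a finite subset of $H$. In particular $H$ is finitely generated, so it is the fundamental group of a closed hyperbolic surface \cite{Stallings}. Such a group has no regular positive cone \cite{AABR}, a contradiction.
\end{proof}

For the rest of this section, assume that the action is minimal. For a non-empty open interval $U$, let $C(U)$ be the connected component of $N(U)$ which contains all the elements $g$ with $g(0)\in U$. We have $hC(U)=C(hU)$, and $C(U')\subseteq C(U)$ whenever $U'\subseteq U$.

\begin{lemma}\label{lem-expand}\leavevmode
\begin{enumerate}
\item There is a finite set $\mathcal I$ of non-degenerate intervals such that, for every non-empty open interval $U$, there are $g\in C(U)$ and $I\in\mathcal I$ with $gI\subseteq U$.
\item There are a non-degenerate compact interval $J$ and $a_1,a_2\in G$ such that $a_1J$ and $a_2J$ are disjoint subsets of $J$.
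\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal I$ consist of the intervals $[y,s(y')]$ with $y,y'\in Y$, $s\in X\cup\{1\}$ and $y<s(y')$. Choose $g,g'$ with $g(0)<g'(0)$ in $U$. One of the inequalities in \eqref{eq-monotone} is strict, which gives (1).

By minimality, a small enough compact neighbourhood $J$ of $0$ has a translate in each $I\in\mathcal I$. By (1), it then has a translate in every open interval. Apply this to two disjoint open intervals in $J$.
\end{proof}

\section{Coarsely Connected Cones Come From Slitherings}\label{sec-slither}

This section proves Theorem \ref{thm-stallings}. Fix a lifted action, a base point $o\in\tM$, and $\varphi(g)=g(0)$.

Choose a continuous, compactly supported function $\chi:\tM\to[0,1]$ with $\sum_g\chi(g\inv q)=1$ for all $q$. Define
$$\psi(q,x)=\sum_{g\in G}\chi(g\inv q)\,g\inv(x),\qquad f(q)=-\psi(q,0).$$
Then $\psi(gq,g(x))=\psi(q,x)$, and each $\psi(q,\cdot)$ is an increasing homeomorphism commuting with the unit translation. By \eqref{eq-defect},
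\begin{equation}\label{eq-f}
|\psi(q,x)-x+f(q)|<1,\qquad |f(gq)-f(q)-\varphi(g)|<2 .
\end{equation}
So $f$ is a continuous version of $\varphi$ on $\tM$, and it changes by a bounded amount over a bounded distance.

\begin{lemma}\label{lem-uniform}
If a compatible positive cone $P$ has $P$ and $P\inv$ coarsely connected, then $\varphi$ is uniform.
\end{lemma}

\begin{proof}
Let $a>0$. We have $\{\varphi>0\}\subseteq P\subseteq\{\varphi\geq0\}$. Right multiplication by a fixed element raises $\varphi$ by as much as we like, so $\{f\geq-a\}$ is at finite Hausdorff distance from $Po$. Since $P$ is coarsely connected, for large $a'$ the set $\{f\geq-a\}$ lies in one component $A^+$ of $\{f>-a'\}$. Likewise, $\{f\leq a\}$ lies in one component $A^-$ of $\{f<a'\}$.

The connected open sets $A^\pm$ cover the simply connected space $\tM$. By the Mayer--Vietoris sequence, $A^+\cap A^-$ is connected. It contains $\{|f|\leq a\}$ and lies in $\{|f|<a'\}$. For $a$ large these two sets are at finite Hausdorff distance, again by right multiplication. So the coarse level sets are coarsely connected.
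\end{proof}

\begin{proposition}\label{prop-slither}
If $\varphi$ is uniform, then $M$ has a slithering which is equivariant for the given lifted action.
\end{proposition}

\begin{proof}
Let $\Phi_s$ be the lift to $\tM$ of the flow given by Theorem \ref{thm-CL}. For each $q$ there is $s>0$ with $f(\Phi_sq)-f(q)>5$. This condition is open in $q$. By \eqref{eq-f}, translating $q$ by an element of $G$ changes the left-hand side by less than $4$. Since $M$ is compact, there is $s_0$ such that every $q$ has some $s\in(0,s_0]$ with $f(\Phi_sq)-f(q)>1$. Iterating, we find a constant $c_0$ with
$$f(\Phi_sq)-f(q)\geq s/s_0-c_0\qquad\text{for all }q\in\tM,\ s\geq0.$$
Hence $\psi(\Phi_sq,x)\to\mp\infty$ as $s\to\pm\infty$, locally uniformly in $(q,x)$.

Write $t_+=\max(t,0)$, and set
$$\Psi(q,x)=\int_{-\infty}^0\bigl(1-\psi(\Phi_sq,x)\bigr)_+\,ds-\int_0^\infty\bigl(1+\psi(\Phi_sq,x)\bigr)_+\,ds .$$
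The integrands have compact support, locally uniformly, so $\Psi$ is continuous. It satisfies $\Psi(gq,g(x))=\Psi(q,x)$.

As $x$ increases, the first integral does not increase and the second does not decrease. At least one of the integrands is positive near $s=0$, so $\Psi(q,\cdot)$ is strictly decreasing. It tends to $\mp\infty$ as $x\to\pm\infty$. There is therefore a unique $F(q)$ with $\Psi(q,F(q))=0$, and the function $F$ is continuous and equivariant.

Along a flow line,
$$\frac{d}{ds}\Psi(\Phi_sq,x)=\bigl(1-\psi(\Phi_sq,x)\bigr)_++\bigl(1+\psi(\Phi_sq,x)\bigr)_+\geq2 .$$
So for each $x$ there is exactly one $s$ with $F(\Phi_sq)=x$, and $F$ increases along the flow. The projection to the orbit space and $F$ together give a continuous bijection $\tM\to\mathcal O\times\R$. It is a homeomorphism by invariance of domain. Thus $F$ is a slithering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stallings}]
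Lemma \ref{lem-uniform} and Proposition \ref{prop-slither} show that (1) implies (2), with $L=L_0$.

Assume (2). Translate the coordinate so that $L=L_0$, and take $o\in L_0$. Then $P$ is compatible with the action, and $F(go)=\varphi(g)$. As in Lemma \ref{lem-uniform}, the sets $Po$ and $P\inv o$ are at finite Hausdorff distance from $F\inv[0,\infty)$ and $F\inv(-\infty,0]$ respectively. These two sets are connected.
\end{proof}

\section{Regular Cones Come From Anosov Flows}\label{sec-anosov}

Let $P$ be a regular positive cone of circle type. By Corollary \ref{cor-minimal}, it is compatible with a minimal lifted action. By Corollary \ref{cor-connected}, Lemma \ref{lem-uniform} and Proposition \ref{prop-slither}, this action comes from a slithering $F$. We keep the notation of Section \ref{sec-monotone} and of Theorem \ref{thm-circle}.

We will show that the connected sets $C(U)$ converge to a single point $m(x)\in S$ as $U$ shrinks to $x$. The map $m$ will turn out to be a covering. Geometrically, the Anosov flow moves each point of $L_x$ towards $m(x)$.

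\subsection{Convergence to the circle at infinity}
Fix $o\in L_0$, and let $D=L_0\cup S$ be the closed disc. Let $\nu(g)$ be a point of $L_0$ nearest to $go$, and set $G_K=\{g:|g(0)|\leq K\}$. We write $g_n\to\zeta\in S$ if the $g_n$ lie in some $G_K$ and $\nu(g_n)\to\zeta$ in $D$. By \eqref{eq-defect}, $N(U)$ lies in some $G_K$ whenever $U$ is bounded. Let $S^{(3)}$ be the space of triples of distinct points of $S$.

\begin{lemma}\label{lem-geometry}\leavevmode
\begin{enumerate}
\item For $g,g'\in G_K$, the word distance from $g$ to $g'$ and the distance in $L_0$ from $\nu(g)$ to $\nu(g')$ are each bounded in terms of the other and $K$. Every point of $S$ is the limit of a sequence in $G$.
\item If $g_n\to\zeta$, then $hg_nb_n\to h\zeta$ for every $h\in G$ and every bounded sequence $b_n$.
\item If $h_n\to\zeta$ and $\eta\neq\eta'$ are in $S$, then $h_n\eta$ or $h_n\eta'$ has a subsequence converging to $\zeta$.
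\item The diagonal action on $\R\times S^{(3)}$ is properly discontinuous and cocompact.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in G_K$, the point $go\in L_{g(0)}$ is at bounded distance from $\nu(g)$. Conversely, each point of $L_0$ is at bounded distance from some $go$. Then $g\inv(0)$ is bounded, and hence so is $g(0)$. Parts (1) and (2) now follow from Theorem \ref{thm-circle}.

For (3), the points $x_n=h_n\inv(0)$ are bounded. So the geodesic of $L_{x_n}$ from $\eta$ to $\eta'$ passes within bounded distance of $o$. Its image under $h_n$ is the geodesic of $L_0$ from $h_n\eta$ to $h_n\eta'$, which therefore passes within bounded distance of $\nu(h_n)$. As $\nu(h_n)\to\zeta$, one of its endpoints approaches $\zeta$.

For (4), let $\beta(x,\theta)\in\tM$ be the centre of the ideal triangle of $L_x$ with vertices $\theta\in S^{(3)}$. The map $\beta$ is equivariant. If $x$ is bounded, then $\beta(x,\theta)$ is at bounded distance from $\beta(0,\theta)$. Also $\beta(0,\cdot)$ is continuous and proper, and $x=F(\beta(x,\theta))$. So a subset of $\R\times S^{(3)}$ is relatively compact if and only if its image under $\beta$ is bounded. Both properties are now inherited from the action on $\tM$.
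\end{proof}

\subsection{Separating the leaf}
The next lemma is the key step. We construct rays in the leaf along which a neighbourhood of $x$ is squeezed away from the translates of $Y$. Two such rays cut the leaf in two.

\begin{lemma}\label{lem-wall}
Let $x\in\R$, and let $\zeta,\zeta'$ be distinct points of $S$. There are an open interval $U\ni x$, neighbourhoods $V,V'$ of $\zeta,\zeta'$ in $D$, and a finite set $E\subset G$, such that every path in $N(U)$ from $\nu\inv(V)$ to $\nu\inv(V')$ meets $E$.
\end{lemma}

\begin{proof}
Take $J,a_1,a_2$ from Lemma \ref{lem-expand}, and let $J^\circ$ be the interior of $J$. Choose $K$ so that $G_K$ contains $N((x-1,x+1))$ and every $g$ with $g\inv(x)\in J$. By Lemma \ref{lem-geometry}(1), there are $r>0$ and a finite set $B\subset G$ with the following properties for all $g,g'\in G_K$.
\begin{itemize}
\item If $g\inv g'\in X\cup\{a_1\inv,a_2\inv\}$, then $\nu(g)$ and $\nu(g')$ are within distance $r$ in $L_0$.
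\item If $\nu(g)$ and $\nu(g')$ are within distance $2r$ in $L_0$, then $g\inv g'\in B$.
\end{itemize}

\emph{Step 1: rays which avoid $N(U)$.} Say that a point has \emph{itinerary} $(j_1,j_2,\dots)$ if it lies in $a_{j_1}\cdots a_{j_k}J$ for all $k$. Since $a_1J$ and $a_2J$ are disjoint, a point has at most one itinerary. Choose a periodic sequence $i_1,i_2,\dots$ in $\{1,2\}$ whose least period $\ell$ is not the least period of the itinerary of any point of the finite set $B(Y)$. Set
$$J_k=a_{i_k}\cdots a_{i_1}J .$$
Suppose that a point lies in infinitely many $J_k$. Then it does so for infinitely many $k$ in one residue class modulo $\ell$, so it has an itinerary of least period $\ell$. Hence $J_k\cap B(Y)=\emptyset$ for all large $k$.

The element $\gamma=a_{i_\ell}\cdots a_{i_1}$ is non-trivial and fixes a point of $J$. It acts on the corresponding leaf as an isometry without fixed points. So $\gamma^{-j}\to\eta_0$ as $j\to\infty$, for some $\eta_0\in S$.

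Given $h\in G$ with $x\in hJ^\circ$, define the \emph{ray}
$$g_k=h\,a_{i_1}\inv\cdots a_{i_k}\inv,\qquad k\geq0.$$
We have $g_k\inv(hJ)=J_k$, so the ray lies in $G_K$. By Lemma \ref{lem-geometry}(2), $g_k\to h\eta_0$. If $g_kb\in N(hJ)$ with $b\in B$, then $b(Y)$ meets $J_k$. Therefore
\begin{equation}\label{eq-avoid}
g_kB\cap N(hJ)=\emptyset\qquad\text{for all large }k.
\end{equation}

\emph{Step 2: the endpoints $h\eta_0$ of the rays are dense in $S$.} The translates of $J^\circ$ cover the connected space $\R$, so the elements $e$ with $J^\circ\cap eJ^\circ\neq\emptyset$ generate $G$. By Theorem \ref{thm-circle}(3), one of them has $e\eta_0\neq\eta_0$. Set $J'=J^\circ\cap eJ^\circ$.

Let $\xi\in S$, and choose $h_n\to\xi$. The points $h_n\inv(x)$ are bounded, and finitely many translates of $J'$ cover any compact interval. After right multiplication by a bounded sequence, we may therefore assume that $h_n\inv(x)\in J'$. Then both $h_n\eta_0$ and $h_ne\eta_0$ are endpoints of rays. By Lemma \ref{lem-geometry}(3), they accumulate at $\xi$.

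\emph{Step 3: separation.} Choose rays $(g_k)$ and $(g'_k)$, starting at $h$ and $h'$, whose endpoints lie in different components of $S\setminus\{\zeta,\zeta'\}$. Join the images under $\nu$ of consecutive elements of each ray by geodesic segments, and join $\nu(h)$ to $\nu(h')$ by one more segment. Together with the two endpoints, we obtain a curve in $D$ which separates $\zeta$ from $\zeta'$. Let $V$ and $V'$ be the components of its complement which contain $\zeta$ and $\zeta'$, and set
$$U=(x-1,x+1)\cap hJ^\circ\cap h'J^\circ .$$

Take a path in $N(U)$ from $\nu\inv(V)$ to $\nu\inv(V')$, and join the images of its consecutive vertices by geodesic segments. The result meets our curve. So some vertex $g$ has $\nu(g)$ within distance $r$ of the segment from $\nu(h)$ to $\nu(h')$, or else lies in some $g_kB$ or $g'_kB$. The first case leaves finitely many possibilities for $g$ by Lemma \ref{lem-geometry}(1), and so does the second by \eqref{eq-avoid}. Let $E$ be the set of these possibilities.
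\end{proof}

\subsection{The map to the circle at infinity}
For $x\in\R$ and $\delta>0$, write $U^+_\delta=(x,x+\delta)$ and $U^-_\delta=(x-\delta,x)$. Since $Y$ is finite,
\begin{equation}\label{eq-escape}
\text{any finite subset of $G$ is disjoint from $N(U^\pm_\delta)$ for small $\delta$.}
\end{equation}

\begin{lemma}\label{lem-onesided}
There are points $m^\pm(x)\in S$ such that $g_n\to m^\pm(x)$ whenever $g_n\in C(U^\pm_{\delta_n})$ and $\delta_n\to0$. They satisfy
$$m^\pm(g(x))=g\,m^\pm(x),\qquad m^\pm(x+1)=m^\pm(x).$$
Both $m^+(x')$ and $m^-(x')$ tend to $m^+(x)$ as $x'\searrow x$, and to $m^-(x)$ as $x'\nearrow x$.
\end{lemma}

\begin{proof}
We treat $m^+$. The closures in $D$ of the sets $\nu(C(U_\delta^+))$ are nested, compact and non-empty. By \eqref{eq-escape}, their intersection lies in $S$. Suppose that it contains two points $\zeta,\zeta'$. Then for all small $\delta$, the connected set $C(U^+_\delta)$ meets the finite set $E$ of Lemma \ref{lem-wall}. This contradicts \eqref{eq-escape}. So the intersection is a single point $m^+(x)$.

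Equivariance follows from $gC(U)=C(gU)$. If $x'\in U^+_\delta$, then $m^\pm(x')$ lies in the closure of $\nu(C(U^+_\delta))$, which gives the last statement.

For each $I\in\mathcal I$, use minimality to choose $b_I\in G$ with $b_I(0)\in I+1$. By Lemma \ref{lem-expand}, there are $g\in C(U^+_\delta)$ and $I\in\mathcal I$ with $gI\subseteq U^+_\delta$. Then $gb_I(0)\in U^+_\delta+1$, so $gb_I\in C(U^+_\delta+1)$. As $\delta\to0$, we have $g\to m^+(x)$ and $gb_I\to m^+(x+1)$. These limits agree by Lemma \ref{lem-geometry}(2).
\end{proof}

\begin{lemma}\label{lem-continuous}
We have $m^+=m^-$. Hence $m=m^\pm:\R\to S$ is continuous.
\end{lemma}

\begin{proof}
Suppose that $m^+(x)\neq m^-(x)$. We claim that $N(\{x\})$ is infinite. Assume that it is finite, and apply Lemma \ref{lem-wall} to the points $m^\pm(x)$. For small $\delta$, the connected set $C((x-\delta,x+\delta))$ contains a path from $C(U^-_\delta)$ to $C(U^+_\delta)$, and this path must meet $E$. It lies in
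$$N(U^-_\delta)\cup N(\{x\})\cup N(U^+_\delta).$$
By \eqref{eq-escape}, we may assume that $N(U^\pm_\delta)$ contains no element of $E$ and no vertex within distance $1$ of $N(\{x\})$. Then the path never enters $N(\{x\})$, so it misses $E$. This contradiction proves the claim.

The set $N(\{x\})$ is a finite union of cosets of $\Stab(x)$, and it is empty unless $x$ lies in the orbit of a point of $Y$. So $x$ lies in one of finitely many orbits, and $\Stab(x)$ is infinite. This stabilizer is a discrete torsion-free group of isometries of $L_x$ fixing both $m^+(x)$ and $m^-(x)$. Hence it is infinite cyclic.

By Lemma \ref{lem-onesided}, the same conclusions hold for all the points $x+n$ with $n\in\Z$. Two of them lie in the same orbit, so $h(x)=x+k$ for some $h\in G$ and some integer $k\neq0$. Now
$$h\Stab(x)h\inv=\Stab(x+k)=\Stab(x).$$
In $G$, the normalizer of an infinite cyclic subgroup is cyclic. So $h^j$ fixes $x$ for some $j\neq0$. This is absurd, as $h^j(x)=x+jk$.
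\end{proof}

\begin{lemma}\label{lem-covering}
The map $m$ is a universal covering of $S$.
\end{lemma}

\begin{proof}
Identify $S$ with $\R/\Z$, and lift $m$ to $\tilde m:\R\to\R$. There is an integer $d$ with $\tilde m(x+1)=\tilde m(x)+d$ for all $x$. The action of each $g$ on $S$ has a unique lift $\tilde g$ such that $\tilde m\circ g=\tilde g\circ\tilde m$.

If $d=0$, then the image of $\tilde m$ is a compact interval or a point, preserved by all $\tilde g$. Its endpoints give a finite invariant subset of $S$, contrary to Theorem \ref{thm-circle}(3). So we may orient $S$ so that $d>0$. Then $\tilde m(x)\to\pm\infty$ as $x\to\pm\infty$, and every $\tilde g$ is increasing.

Consider the set
$$\{x\in\R:\tilde m(y)\leq\tilde m(x)\text{ for all }y\leq x\}.$$
It is closed and $G$-invariant. It contains any point where $\tilde m$ attains its maximum on $(-\infty,0]$. By minimality it is all of $\R$, so $\tilde m$ is non-decreasing. The set of points near which $\tilde m$ is constant is open, $G$-invariant and not all of $\R$. By minimality it is empty. Thus $\tilde m$ is a homeomorphism.
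\end{proof}

\begin{proposition}\label{prop-anosov}
The manifold $M$ carries an $\R$-covered Anosov flow with co-oriented weak stable foliation, such that $P=P(L,c)$ for some leaf $L$ and some generator $c$ of its stabilizer.
\end{proposition}

\begin{proof}
We first check that $\Stab(0)$ is non-trivial. Otherwise $N(\{0\})$ is finite, so for small $\delta$ no vertex of $N((0,\delta))$ is within distance $1$ of it. Choose $g$ with $0<g(0)<\delta$. By \eqref{eq-monotone}, a path in $N(\{0\})\cup N((0,\delta))$ joins $1\in N(\{0\})$ to $g\in N((0,\delta))$. This is impossible.

Next, use $\tilde m$ as a new coordinate on the line, normalized so that $\tilde m(0)=0$. The action is again a lifted action compatible with $P$, and $m$ becomes the projection $\R\to\R/\Z$. The map
$$\Theta\to\R\times S^{(3)},\qquad (x,y,z)\mapsto\bigl(x,(m(x),m(y),m(z))\bigr)$$
is equivariant. It is a homeomorphism onto the closed set of pairs $(x,\theta)$ in which $\theta$ is positively oriented and begins with $m(x)$. By Lemma \ref{lem-geometry}(4), the action on $\Theta$ is properly discontinuous and cocompact.

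Theorem \ref{thm-triples}(2) now provides the flow. Its weak stable foliation is co-oriented because $G$ acts by increasing homeomorphisms. Let $L$ be the leaf corresponding to $0$. Its stabilizer is infinite cyclic, and we let $c$ be the generator which lies in $P$. Then $P$ contains $P(L,c)$, so the two positive cones are equal.
\end{proof}

\section{Anosov Flows Give Regular Cones}\label{sec-converse}

It remains to show that each $P(L,c)$ is regular, and to deduce the corollaries. We use the coordinate of Theorem \ref{thm-triples}(1), translated so that $L$ corresponds to $0$. In particular, $P(L,c)$ is of circle type.

\begin{proposition}\label{prop-converse}
The cone $P(L,c)$ is regular.
\end{proposition}

\begin{proof}
Let $Q=\{g:g(0)>0\}$. We will find a finite set $Q_0\subset Q$ such that every element of $Q$ is a product of elements of $Q_0\cup\{c,c\inv\}$. Then $Q$ is represented by the words in these letters which contain a letter of $Q_0$, and the proposition follows. By minimality, every element of $Q$ is a product of elements $g$ with $0<g(0)<1$, so it is enough to treat these. For this purpose we may assume that $0$ is an attracting fixed point of $c$.

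Let $p\in(0,1)$ be the repelling fixed point of $c$. As $n\to\infty$, the map $c^{-n}$ attracts $(0,1)$ to $p$, and $(-1,0)$ to $p-1$. By moving the middle coordinate into a fundamental domain for $c$, we find a compact set $\Delta_0\subset\Theta$ with the following properties.
\begin{itemize}
\item If $z\in(0,1)$, then $(0,y,z)\in\langle c\rangle\Delta_0$ for all $y>0$ close enough to $0$.
\item If $x\in(-1,0)$, then $(x,y,0)\in\langle c\rangle\Delta_0$ for all $y<0$ close enough to $0$.
\end{itemize}
Choose a compact set $\Delta_1$ with $G\Delta_1=\Theta$. Choose $\varepsilon>0$ so that $\Delta_2=\Delta_1+(0,\varepsilon,0)$ lies in $\Theta$, and set $\Delta=\Delta_0\cup\Delta_1\cup\Delta_2$. The set $\Omega=\{h:h\Delta\cap\Delta\neq\emptyset\}$ is finite. By minimality, there is a finite set $B\ni1$ such that $(y,y+\varepsilon)$ meets $B(0)$ whenever $(x,y,z)\in\Delta_1$. Set
$$Q_0=Q\cap B\inv\Omega B .$$

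Let $z=g(0)\in(0,1)$. Choose $y_0\in(0,z)$ so small that $(0,y_0,z)\in c^k\Delta_0$ for some $k$. Given $y_i$, choose $h_i\in G$ with $(0,y_i,z)\in h_i\Delta_1$, and set
$$y_{i+1}=h_i\bigl(h_i\inv(y_i)+\varepsilon\bigr).$$
Then $(0,y_{i+1},z)\in h_i\Delta_2$. Hence $y_i<y_{i+1}<z$ and $h_i\inv h_{i+1}\in\Omega$.

We claim that $y_i\to z$. Otherwise the triples $(0,y_i,z)$ converge in $\Theta$, so the $h_i$ take finitely many values. This is incompatible with $y_{i+1}-y_i\to0$ and $h_i\inv(y_{i+1})-h_i\inv(y_i)=\varepsilon$.

Since $g\inv(0)\in(-1,0)$, it follows that $(0,y_n,z)\in gc^l\Delta_0$ for some $n$ and $l$. Thus $c^{-k}h_0$ and $h_n\inv gc^l$ belong to $\Omega$. Choose $g_i\in h_iB$ with $y_i<g_i(0)<y_{i+1}$. Along the sequence
$$c^k,\ g_0,\ g_1,\ \dots,\ g_n,\ gc^l,$$
the image of $0$ strictly increases. So each term is obtained from the previous one by right multiplication by an element of $Q_0$, and $g$ has the required form.
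\end{proof}

Propositions \ref{prop-anosov} and \ref{prop-converse} together prove Theorem \ref{thm-main}.

\begin{proof}[Proof of Corollary \ref{cor-Lspace}]
By Corollary \ref{cor-connected} and Theorem \ref{thm-stallings}, $M$ has a slithering, and hence a co-orientable taut foliation. Such a manifold is not an $L$-space \cite{OS,Bowden,KR}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fg}]
By Theorem \ref{thm-main}, the cone is some $P(L,c)$. Let $E$ be a finite subset of it. Since $0$ is an attracting or repelling fixed point of $c$, we have $c(x)>x$ for all $x$ close to $0$ on one side. Taking $x$ closer to $0$, we get $e(x)>x$ for all $e\in E$.

Choose such an $x$ in the orbit of $0$. The corresponding leaf $L'$ has an infinite cyclic stabilizer $\langle c'\rangle$. The cones $P(L',c')$ and $P(L',c'^{-1})$ are distinct, and both contain $E$. So $P(L,c)$ is not isolated. The second statement follows, because a finitely generated positive cone is both regular and isolated.
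\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-eight}]
If $r$ is not an integer, then $M$ carries no Anosov flow, by a theorem of Yu \cite{Yu}. If $r$ is an integer, then $M$ carries Goodman's flow, which is obtained by surgery on the suspension of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This flow is $\R$-covered \cite{FenleyA}. Its weak stable foliation is co-orientable because the eigenvalues are positive. Now apply Theorem \ref{thm-main}.
\end{proof}

\end{document}
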